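\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\tB}{\widetilde{B}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}

\title{Polynomial Betti Number Bounds for Einstein and Pinched Manifolds of Nonnegative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-th Betti number of a closed $n$-manifold of nonnegative sectional curvature is expected to be at most $\binom nk$. For fixed $k\ge2$, the known estimates are not even polynomial in $n$.

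We obtain a polynomial estimate when the Ricci curvature is pinched. If $0\le\sec\le1$ and $\Ric\ge\delta$ with $0<\delta\le1$, then $b_k(M;\R)\le(Cn^5/\delta)^{k-1}$ for all $k\ge2$, where $C$ is a universal constant. Nothing is assumed about the volume or the injectivity radius. In particular, every closed Einstein manifold of nonnegative sectional curvature satisfies $b_k(M;\R)\le(Cn^5)^{k-1}$. For even-dimensional $\delta$-pinched manifolds, we prove the expected inequality $b_k(M;\R)\le\binom nk$ itself for all $k\le c(\delta)\,n$.

The proof compares two counts in the loop space. Many classes in one degree force a very large number of independent products in higher degrees. On the other hand, the number of geodesics available to carry these products grows only by a polynomial factor per unit of Morse index. Collapse is handled by letting one endpoint move in a ball whose real Betti numbers are at most twice those of a torus.
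\end{abstract}

\section{Introduction}

How much homology can a closed $n$-manifold of nonnegative sectional curvature have? Gromov \cite{Gr} proved that the sum of its Betti numbers is bounded by a constant depending only on $n$, and he conjectured that the torus is extremal. Degree by degree, the expected inequality is
\begin{equation}\label{eq:conj}
b_k(M)\le\binom nk .
\end{equation}
Gromov's constant is doubly exponential in $n$, and Abresch \cite{Ab} lowered it to the exponential of a polynomial. For fixed $k$, however, the right-hand side of \eqref{eq:conj} is a polynomial in $n$. With real coefficients, \eqref{eq:conj} holds for $k=1$ by Bochner's theorem, and for all $k$ when the curvature operator is nonnegative \cite{GM}. It would also follow from Bott's conjecture on rational ellipticity \cite{Pav}.

Two methods take advantage of an additional upper curvature bound. The first is the Bochner technique. It gives vanishing theorems under strong enough pinching (see \cite{LMP} for recent results), and otherwise it bounds $b_k$ by $\binom nk$ times a factor that depends on the negative part of the Weitzenb\"ock term and on $n$ \cite{Be,Li}. The second goes back to Berger and Bott \cite{BB}, who bounded the Betti numbers of the loop space of a positively curved manifold by the average number of geodesics between two points. Paternain and Petean \cite{PP} used geodesic counting and entropy for simply connected Einstein manifolds with $\sec\ge0$. They showed that the ranks of the homotopy groups grow at exponential rate at most $\frac\pi2\sqrt{n-1}\,(n-2)$ in the degree. To our knowledge, neither method has given a bound on $b_2$ that is polynomial in $n$, even for Einstein metrics.

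In this paper we prove such a bound in every fixed degree. If $0\le\sec\le1$ and $\Ric\ge\delta$ with $0<\delta\le 1$, then
\[
b_k(M;\R)\le\Big(\frac{Cn^5}{\delta}\Big)^{k-1}\qquad(k\ge2),
\]
and the same bound holds for the rank of $\pi_k(M)$ (Theorem \ref{th:main}). This covers all metrics with $\sec\ge0$ and $\delta\le\Ric\le1$, hence all non-flat Einstein metrics with $\sec\ge0$, and also all $\delta$-pinched metrics. For simply connected manifolds we get a polynomial bound over every field, at the price of a logarithmic dependence on the injectivity radius (Theorem \ref{th:fields}). For even-dimensional $\delta$-pinched manifolds we obtain \eqref{eq:conj}, over $\R$, in a range of degrees proportional to $n$ (Theorem \ref{th:pinched}). We do not prove Gromov's conjecture in general, and our arguments use both the upper bound on $\sec$ and the lower bound on $\Ric$.

A direct count of geodesics cannot give a polynomial bound, because volume comparison costs a factor exponential in $n$. We arrange to pay this factor only once. Specifically, we bound the number of geodesics of index $d$ by $e^QK^d$, where $Q$ and $K$ are polynomial in $n$. If the cohomology of the loop space has $s$ generators in degree $j$, then its Hopf algebra structure provides $\binom sQ$ independent classes in degree $jQ$. Taking $Q$-th roots gives $s\le eQK^j$.

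The remaining difficulty is collapse. The average number of geodesics between two points has the volume of $M$ in its denominator, and our hypotheses allow this volume to be arbitrarily small, as Berger spheres show. We therefore replace one endpoint condition by a smooth penalty, which confines the endpoint to a ball $O$. The volume then cancels out of the count. In exchange, the count only bounds the rank of a map between two nested path spaces, and we must control the cohomology of $O$. We show that any point is the center of a ball of radius at least $e^{-Cn^2}$ whose $k$-th real Betti number is less than $2\binom nk$. This step combines Gromov's idea of almost orthogonal directions at separated scales \cite{Gr}, gradient flows of semiconcave functions \cite{Pe}, and a Gram determinant argument of the kind used by Colding and Minicozzi for harmonic functions \cite{CM}.

Section \ref{sec:prelim} introduces the path spaces and the local covers. The count of geodesics and its algebraic consequences occupy Section \ref{sec:struct}. The balls needed in the collapsed case are constructed in Section \ref{sec:collapsed}, and the Betti number bounds are deduced in Section \ref{sec:appl}.

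\section{Path spaces and local covers}\label{sec:prelim}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n\ge2$ with
\[
0\le\sec\le1 .
\]
We write $B(q,r)$ for open balls and $\omega_n$ for the volume of the Euclidean unit ball. The letters $C$ and $c$ denote positive universal constants, whose values may change from line to line. They never depend on $n$, on $M$, or on the degree.

\paragraph{Index and length.}
The index of a geodesic is its Morse index with fixed endpoints. Given $\ell\ge1$, we say that $M$ satisfies condition $(I_\ell)$ if every geodesic of length greater than $\ell$ has index at least $n-1$.

\begin{lemma}\label{lem:length}
Let $0<\delta\le1$. If $\Ric\ge\delta$, then $(I_\ell)$ holds with $\ell=\pi n^{3/2}\delta^{-1/2}$. If $\sec\ge\delta$, it holds with $\ell=\pi\delta^{-1/2}$. Under $(I_\ell)$, every geodesic of index at most $d$ has length at most
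\[
\ell_d:=\ell\Big(1+\frac d{n-1}\Big).
\]
\end{lemma}
\begin{proof}
The index is superadditive when a geodesic is cut into pieces. If $\Ric\ge\delta$, each piece longer than $\pi\sqrt{(n-1)/\delta}$ has positive index, by Myers' argument. This gives the first claim, and the second is Sturm comparison. Finally, a geodesic longer than $\ell_d$ can be cut into $1+\lfloor d/(n-1)\rfloor$ pieces longer than $\ell$, so its index exceeds $d$.
\end{proof}

\paragraph{Path spaces.}
Fix $p,q\in M$ and an open set $O\ni q$. Let $P$ be the Hilbert manifold of $H^1$ paths $\gamma:[0,1]\to M$ with $\gamma(1)=p$, and put
\[
P_O=\{\gamma\in P:\gamma(0)\in O\},\qquad \Omega=\{\gamma\in P:\gamma(0)=q\}.
\]
These spaces are weakly equivalent to the corresponding spaces of continuous paths. Thus $P$ is contractible, $\Omega$ is a model of the loop space of $M$, and we may use the Serre spectral sequences of $\Omega\to P\to M$ and $\Omega\to P_O\to O$. Up to homotopy, the inclusion $\Omega\hookrightarrow P_O$ does not depend on $p$. The energy of a path is $E(\gamma)=\frac12\int_0^1|\gamma'|^2$.

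\paragraph{Local covers.}
For $x\in M$ and $s\le3$, the map $\exp_x$ is a local diffeomorphism on the open ball $\tB_x(s)\subset T_xM$ of radius $s$. We give this ball the pulled-back metric $\tilde g$, and we write $\rho(w)=|w|$. The following facts are standard consequences of Rauch and Bishop comparison.
\begin{itemize}
\item[--] If $g_0$ is the Euclidean metric, then $(\sin\rho/\rho)^2g_0\le\tilde g\le g_0$.
\item[--] The volume density of $\tilde g$ is nonincreasing along rays.
\item[--] The eigenvalues of $\Hess(\rho^2/2)$ lie in $[\rho\cot\rho,1]$.
\end{itemize}
Let $N(x,y,s)$ be the number of preimages of $y$ in $\tB_x(s)$. It counts the geodesics from $x$ to $y$ of length less than $s$, so it is symmetric in $x$ and $y$. For every function $u\ge0$ on $M$,
\begin{equation}\label{eq:push}
\int_{\tB_x(s)}u\circ\exp_x\,d\!\vol_{\tilde g}=\int_MN(x,y,s)\,u(y)\,dy .
\end{equation}
The next lemma is a form of the lifting argument of Cheeger, Gromov and Taylor \cite{CGT}.

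\begin{lemma}\label{lem:lifts}
If $s+d(y,z)\le3$, then $N(x,y,s)\le N(x,z,s+d(y,z))$. Moreover, for all $r\le1$ and $q,y\in M$,
\[
N(q,y,r)\,\vol B(q,r)\le\vol\tB_q(3r)\qquad\text{and}\qquad N(q,y,r)\le12^n\,N(q,q,r/2).
\]
\end{lemma}
\begin{proof}
Lift a minimizing geodesic from $y$ to $z$, starting at each preimage of $y$ in $\tB_x(s)$. Since $\rho$ is $1$-Lipschitz for $\tilde g$, the lifts exist and stay in $\tB_x(s+d(y,z))$. Their endpoints are distinct, by uniqueness of lifts. This proves the first claim.

For the others we may assume that $y\in B(q,r)$. Then $N(q,y,r)\le N(q,z,3r)$ for all $z\in B(q,r)$. Integrating over $z$ and using \eqref{eq:push} gives the second claim. Next,
\[
\vol\tB_q(r/4)=\int_{B(q,r/4)}N(q,z,r/4)\,dz\le N(q,q,r/2)\,\vol B(q,r).
\]
Since $\vol\tB_q(3r)\le12^n\vol\tB_q(r/4)$, the third claim follows from the second.
\end{proof}

\begin{corollary}\label{cor:bump}
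Let $q\in M$ and $r\le1$. Put $\nu=1$ if $r\le\inj(q)$, and $\nu=12^n$ otherwise. There is a smooth function $\psi$ on $M$, supported in $B(q,r)$, such that $\psi(q)=1$ and $\|\Hess\psi\|\le C\nu/r^2$ in operator norm.
\end{corollary}
\begin{proof}
Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let $\psi_0(y)$ be the sum of $\chi(|w|^2/r^2)$ over the preimages $w$ of $y$ in $\tB_q(r)$. This function is smooth, each term has Hessian of norm at most $C/r^2$, and $\psi_0(q)\ge N(q,q,r/2)\ge1$. The number of terms is at most $\nu N(q,q,r/2)$, by Lemma \ref{lem:lifts}. Take $\psi=\psi_0/\psi_0(q)$.
\end{proof}

\section{Structural properties of the path spaces}\label{sec:struct}

Homology and cohomology are taken with coefficients in a field $\F$. Betti numbers depend only on its characteristic, so we assume that $\F$ is a prime field.

\subsection{Results on geodesics}

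We begin with a Jacobian estimate in which the upper curvature bound is paid for once per focal point, rather than once per unit of time.

\begin{lemma}\label{lem:jacobi}
Let $0<a\le\sigma$, and let $\mathcal R(t)$, $t\in[0,1]$, be a smooth family of symmetric $n\times n$ matrices with $0\le\mathcal R\le\sigma^2$. Let $J$ be the matrix solution of $J''+\mathcal RJ=0$ with $J(0)=\mathrm{Id}$ and $J'(0)=S_0$, where $S_0$ is symmetric. Assume that $J(1)$ is invertible, and let $d=\sum_{0<t<1}\dim\ker J(t)$. Then
\[
|\det J(1)|\le\Big(1+\frac{\|S_0\|}a\Big)^n\,e^{na/2}\,\Big(\frac\sigma a\Big)^d .
\]
\end{lemma}
\begin{proof}
The matrix $J^TJ'$ is symmetric, $J$ and $J'$ have no common kernel, and $J(t)$ is singular at only finitely many times. At the other times, $S=J'J^{-1}$ is symmetric and satisfies $S'=-S^2-\mathcal R$. Define a nonnegative $C^1$ function $\theta$ by
\[
\theta(s)=\tfrac12\log(1+s^2/a^2)\quad(s\ge0),\qquad \theta(s)=\tfrac12\log(1+s^2/\sigma^2)\quad(s\le0),
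\]
and put $\Lambda=\log|\det J|+\tr\theta(S)$.

At a nonsingular time, choose an orthonormal eigenbasis of $S$, with eigenvalues $s_i$. Let $\kappa_i=a$ if $s_i\ge0$, and $\kappa_i=\sigma$ otherwise. Then
\[
\Lambda'=\tr S+\tr\big(\theta'(S)S'\big)=\sum_{i=1}^n\frac{s_i\,(\kappa_i^2-\mathcal R_{ii})}{\kappa_i^2+s_i^2}.
\]
A term with $s_i<0$ is nonpositive, because $\mathcal R_{ii}\le\sigma^2$. A term with $s_i\ge0$ is at most $a/2$, because $\mathcal R_{ii}\ge0$. Hence $\Lambda'\le na/2$.

Now let $t_0$ be a singular time, with $\mu=\dim\ker J(t_0)$. Write
\[
\Lambda=\tfrac12\log\det\big(J^TJ+\sigma^{-2}J'^TJ'\big)+\sum_i\eta(s_i),\qquad\eta(s)=\theta(s)-\tfrac12\log(1+s^2/\sigma^2).
\]
The first summand is continuous at $t_0$, and $\eta$ is continuous with values in $[0,\log(\sigma/a)]$. The matrix $U=(J+iJ')(J-iJ')^{-1}$ is unitary and continuous on $[0,1]$. At nonsingular times its eigenvalues are $(1+is_j)/(1-is_j)$. Since $U+\mathrm{Id}=2J(J-iJ')^{-1}$, the eigenvalue $-1$ of $U(t_0)$ has multiplicity $\mu$. Therefore $n-\mu$ of the $s_j$ have finite limits at $t_0$, and these limits are the same from both sides. It follows that $\Lambda$ increases by at most $\mu\log(\sigma/a)$ across $t_0$.

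Altogether,
\[
\log|\det J(1)|\le\Lambda(1)\le\Lambda(0)+na/2+d\log(\sigma/a),
\]
and $\Lambda(0)=\tr\theta(S_0)\le n\log(1+\|S_0\|/a)$.
\end{proof}

Given a smooth function $F$ on $M$, consider the functional
\[
A(\gamma)=E(\gamma)+F(\gamma(0))
\]
on $P$. It is bounded below and satisfies the Palais--Smale condition, so the Morse inequalities apply to it whenever its critical points are nondegenerate \cite{Pal}. We count these critical points by averaging over $p$, as Berger and Bott did for fixed endpoints \cite{BB}.

\begin{lemma}\label{lem:count}
Assume $(I_\ell)$. Let $d\ge0$ and $a=1+d/(n-1)$. For all $p$ in a set of positive measure, the critical points of $A$ are nondegenerate, and the number of those of index $d$ is at most
\[
Z=\Big(1+\frac{\sup\|\Hess F\|}a\Big)^n e^{na/2}\,\ell^{\,d}.
\]
\end{lemma}
\begin{proof}
By the first variation formula, the critical points are the geodesics with $\gamma'(0)=\nabla F(\gamma(0))$ and $\gamma(1)=p$. They correspond to the points of $\Psi^{-1}(p)$, where $\Psi(x)=\exp_x\nabla F(x)$.

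For $x\in M$, let $\gamma_x(t)=\exp_x(t\nabla F(x))$. In a parallel orthonormal frame along $\gamma_x$, the differential $d\Psi_x$ is $J(1)$, where $J$ solves the Jacobi equation with $J(0)=\mathrm{Id}$ and $J'(0)=\Hess F(x)$. The second variation of $A$ at $\gamma_x$ is
\[
\int_0^1\big(|V'|^2-\langle\mathcal RV,V\rangle\big)\,dt+\Hess F\big(V(0),V(0)\big),\qquad V(1)=0,
\]
where $0\le\mathcal R\le|\gamma_x'|^2$. By the Morse index theorem for this boundary condition \cite{Du}, the form is nondegenerate exactly when $J(1)$ is invertible, and its index is $\sum_{0<t<1}\dim\ker J(t)$.

Let $D\subset M$ be the open set where this form is nondegenerate of index $d$. For $x\in D$, restriction to the fields with $V(0)=0$ shows that $\gamma_x$ has index at most $d$. So $|\gamma_x'|\le\ell_d=a\ell$ by Lemma \ref{lem:length}. Lemma \ref{lem:jacobi}, with $\sigma=a\ell$, gives $|\det d\Psi|\le Z$ on $D$. By the area formula,
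\[
\int_M\#\big(D\cap\Psi^{-1}(p)\big)\,dp=\int_D|\det d\Psi|\le Z\vol M .
\]
The integrand on the left is thus at most $Z$ on a set of positive measure. Almost every point of this set is a regular value of $\Psi$.
\end{proof}

The sublevel sets of $A$ need not have the homology of $\Omega$. However, for a suitable $F$ one of them lies between a sublevel set of $\Omega$ and the space $P_O$, and this is enough to bound a rank. Arguments with ranks of nested inclusions are classical; see \cite{Gr}, or the Sandwich Lemma in \cite{CO}.

\begin{theorem}\label{th:rank}
There is a universal constant $C_0\ge e$ with the following property. Assume $(I_\ell)$, let $O=B(q,r)$ with $r\le1$, and let $\nu$ be as in Corollary \ref{cor:bump}. Put
\begin{equation}\label{eq:QK}
Q=\big\lceil n\log(C_0\nu\ell^2/r^2)\big\rceil,\qquad K=e^3\ell .
\end{equation}
Then, for every $d\ge0$, the map $H_d(\Omega)\to H_d(P_O)$ has rank at most $e^QK^d$.
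\end{theorem}
\begin{proof}
Fix $d$, and let $a=1+d/(n-1)$ and $\lambda=\ell_d^{\,2}=a^2\ell^2$. Take $F=\lambda(1-\psi)$, with $\psi$ from Corollary \ref{cor:bump}. Choose $p$ as in Lemma \ref{lem:count}, and such that it is also a regular value of $\exp_q$. Since $F(q)=0$ and $F=\lambda$ outside $O$, we have inclusions
\[
\Omega\cap\{E<\lambda\}\ \hookrightarrow\ P\cap\{A<\lambda\}\ \hookrightarrow\ P_O .
\]
By Lemma \ref{lem:length}, all the geodesics in $\Omega$ of index at most $d$ have energy at most $\lambda/2$. Morse theory then shows that $H_d(\Omega\cap\{E<\lambda\})\to H_d(\Omega)$ is onto. So the rank to be estimated equals the rank of $H_d(\Omega\cap\{E<\lambda\})\to H_d(P_O)$. This is at most $\dim H_d(P\cap\{A<\lambda\})$, which is at most $Z$ by the Morse inequalities.

Finally, $\|\Hess F\|\le C\nu a^2\ell^2/r^2$, $a^n\le e^{2d}$ and $e^{na/2}\le e^{n/2+d}$. Therefore
\[
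Z\le(C\nu a\ell^2/r^2)^n\,e^{n/2+d}\,\ell^{\,d}\le(C_0\nu\ell^2/r^2)^n(e^3\ell)^d.\qedhere
\]
\end{proof}

\subsection{Results on cohomology}

In this subsection $M$ is simply connected, and we keep the hypotheses and notation of Theorem \ref{th:rank}. Let $\I$ be the image of $H^*(P_O)\to H^*(\Omega)$. It is a graded subalgebra, and $\dim\I^d\le e^QK^d$ for all $d$. An element of $H^*(\Omega)$ is called decomposable if it is a sum of products of elements of positive degree.

\begin{lemma}\label{lem:gens}
For $j\ge1$, let $s_j$ be the dimension of the image of $\I^j$ in the quotient of $H^j(\Omega)$ by the decomposable elements. Then $s_j\le eQK^j$.
\end{lemma}
\begin{proof}
We may assume that $s:=s_j\ge Q$. The algebra $H^*(\Omega)$ is a connected graded-commutative Hopf algebra of finite type over a perfect field. By Borel's theorem \cite[Theorem 3C.4]{Ha}, it is isomorphic as an algebra to a tensor product of exterior, polynomial and truncated polynomial algebras, each on one generator.

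Let $y_1,\dots,y_t$ be the generators of degree $j$. After Gaussian elimination and renumbering, we find $x_1,\dots,x_s\in\I^j$ such that each $x_i-y_i$ is a linear combination of $y_{s+1},\dots,y_t$ and of decomposable elements. Take the quotient of $H^*(\Omega)$ by $y_1^2,\dots,y_s^2$ and by all the generators other than $y_1,\dots,y_s$. In this quotient $x_i$ maps to $y_i$, and the square-free monomials in $y_1,\dots,y_s$ form a basis. So the products of $Q$ distinct $x_i$ are linearly independent elements of $\I^{jQ}$. Hence
\[
(s/Q)^Q\le\binom sQ\le e^QK^{jQ},
\]
and we take $Q$-th roots.
\end{proof}

If $O$ has little cohomology, then $\I$ has small codimension, and the lemma controls all of $H^*(\Omega)$.

\begin{theorem}\label{th:struct}
Let $M$ be simply connected and satisfy $(I_\ell)$. Let $O=B(q,r)$ with $r\le1$, and assume that $b_i(O;\F)\le n^i$ for all $i\ge2$. Put $Y=16\max\{eQK,n^2\}$, with $Q$ and $K$ given by \eqref{eq:QK}. Then, for all $k\ge2$,
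\[
b_{k-1}(\Omega;\F)\le Y^{k-1}\qquad\text{and}\qquad b_k(M;\F)\le Y^{k-1}.
\]
\end{theorem}
\begin{proof}
Write $\beta_j=b_j(\Omega;\F)$ and $X=Y/16$. The fibration $P_O\to O$ is the restriction of a fibration over the simply connected space $M$. Its spectral sequence therefore has $E_2^{i,j}=H^i(O)\otimes H^j(\Omega)$, and $\I^j=E_\infty^{0,j}$. The differentials leaving position $(0,j)$ land in the positions $(i+1,j-i)$ with $1\le i\le j$. Since $b_{i+1}(O)\le n^{2i}\le X^i$ for $i\ge1$, the codimension of $\I^j$ in $H^j(\Omega)$ is at most $\sum_{i=1}^jX^i\beta_{j-i}$.

The decomposable elements of degree $j$ span a space of dimension at most $\sum_{i=1}^{j-1}\beta_i\beta_{j-i}$, and $s_j\le X^j$ by Lemma \ref{lem:gens}. Thus, for $j\ge1$,
\[
\beta_j\le X^j+\sum_{i=1}^{j-1}\beta_i\beta_{j-i}+\sum_{i=1}^jX^i\beta_{j-i}.
\]
Let $u_m=\sum_{j=1}^m\beta_jY^{-j}$, with $u_0=0$. Dividing by $Y^j$ and summing gives
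\[
u_m\le\tfrac1{15}+u_{m-1}^2+\tfrac1{15}(1+u_{m-1}).
\]
By induction, $u_m\le\frac14$ for all $m$. This proves the first bound.

Now consider $\Omega\to P\to M$. As $P$ is contractible, all of $E_2^{k,0}=H^k(M)$ must be killed by differentials coming from the positions $(i,k-1-i)$ with $0\le i\le k-2$. So $b_k(M)\le\sum_{i=0}^{k-2}b_i(M)\beta_{k-1-i}$. Assuming inductively that $b_i(M)\le Y^i$ for $i<k$, we get $b_k(M)\le Y^{k-1}u_{k-1}\le Y^{k-1}$.
\end{proof}

\section{The case of collapsed manifolds}\label{sec:collapsed}

When $r\le\inj(q)$, the ball $O$ is contractible and Theorem \ref{th:struct} applies directly. The resulting bound involves $\log(1/r)$. For real coefficients, the following result provides a ball whose radius is bounded below in terms of $n$ alone. It needs no positive lower bound on the Ricci curvature.

\begin{theorem}\label{th:ball}
Let $M$ be closed and oriented with $0\le\sec\le1$, and let $q\in M$. There is a radius $r\in[e^{-Cn^2},1]$ such that
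\[
b_k\big(B(q,r);\R\big)<2\binom nk\qquad\text{for all }0\le k\le n .
\]
\end{theorem}

In Section \ref{sec:window} we find a long range of radii over which balls can be shrunk with little distortion. This forces the harmonic representatives of cohomology classes to grow slowly. In Section \ref{sec:growth} we show that, outside at most $\binom nk$ dimensions, harmonic forms grow at a definite rate. The two estimates are compared in Section \ref{sec:proofball}. We abbreviate $B(s)=B(q,s)$.

\subsection{Shrinking balls with small distortion}\label{sec:window}

We use the following facts about gradient flows \cite[Sections 1--2]{Pe}. Let $\varphi$ be a Lipschitz function on $M$ that is $1$-concave, meaning that $\varphi(\gamma(t))-t^2/2$ is concave along every unit speed geodesic $\gamma$. Its gradient flow $\Phi_t$, $t\ge0$, is continuous in both variables, and $\Phi_t$ is $e^t$-Lipschitz. Its trajectories are Lipschitz, and for all $y,z\in M$ and almost all $t$,
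\begin{equation}\label{eq:evi}
\frac d{dt}\,\tfrac12d(z,\Phi_ty)^2\le\varphi(\Phi_ty)-\varphi(z)+\tfrac12d(z,\Phi_ty)^2 .
\end{equation}

\begin{lemma}\label{lem:window}
Let $R_0>0$ and $\Theta\ge400n$. There is $R\in[R_0\Theta^{-6n},R_0]$ such that the following hold, with $r=R/\Theta$.
\begin{itemize}
\item[(i)] The inclusion $B(r)\hookrightarrow B(R)$ is a homotopy equivalence.
\item[(ii)] There is a smooth $(4\Theta)^{1/(12n)}$-Lipschitz map $h:M\to M$ that sends $B(R)$ into $B(3r/4)$ and whose restriction to $B(R)$ is homotopic to the identity within $B(R)$.
\end{itemize}
\end{lemma}
\begin{proof}
Define
\[
\varphi(y)=\tfrac12\min_{x\in M}\big(d(x,y)^2-d(x,q)^2\big).
\]
Since $\sec\ge0$, this is a minimum of $1$-concave functions, so it is $1$-concave. We have $\varphi(q)=0$, and the choice $x=y$ gives $\varphi(y)\le-\frac12d(q,y)^2$. Call a point $y\ne q$ \emph{slow} if $\varphi(y)>-13n\,d(q,y)^2$.

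We first show that slow points occur at few scales. Let $y_1,\dots,y_m$ be slow points whose distances $s_i=d(q,y_i)$ satisfy $s_{i+1}\le\varepsilon s_i$, where $\varepsilon=1/(200n)$. Let $v_i\in T_qM$ be the unit initial vector of a minimizing geodesic to $y_i$. For $i<j$, the slowness of $y_j$ and Toponogov's theorem give
\[
s_i^2-26n\,s_j^2<d(y_i,y_j)^2\le s_i^2+s_j^2-2s_is_j\langle v_i,v_j\rangle .
\]
Hence $\langle v_i,v_j\rangle\le14n\,\varepsilon^{j-i}$.

Write the Gram matrix of the $v_i$ as $G=\mathrm{Id}+G_+-G_-$, where $G_\pm$ collect the positive and negative parts of the off-diagonal entries. The row sums of $G_+$ are at most $28n\varepsilon/(1-\varepsilon)\le\frac14$, so $\|G_+\|\le\frac14$. Since $G\ge0$, the largest eigenvalue of $G_-$ is at most $\frac54$. The entries of $G_-$ are nonnegative, so by the Perron--Frobenius theorem this eigenvalue equals $\|G_-\|$. Therefore $\|G\|\le\frac52$. As $G$ has rank at most $n$, we get $m=\tr G\le5n/2$.

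Consider the $3n$ intervals $[R_i/(2\Theta),R_i]$, where $R_i=R_0\Theta^{-2i}$ and $1\le i\le3n$. We have $R_{i+1}\le\varepsilon R_i/(2\Theta)$. So one of these intervals, say $[r/2,R]$, contains the distance from $q$ of no slow point.

Let $\Phi_t$ be the gradient flow of $\varphi$, and apply \eqref{eq:evi} with $z=q$. The function $\varrho(t)=d(q,\Phi_ty)$ is nonincreasing, and it satisfies $\varrho'\le-12n\varrho$ while it lies in $[r/2,R]$. Put $T=\log(2\Theta)/(12n)$. The maps $\Phi_t$ send each of $B(r)$ and $B(R)$ into itself, and $\Phi_T$ sends $B(R)$ into the closed ball of radius $r/2$. This proves (i).

The map $\Phi_T$ is $(2\Theta)^{1/(12n)}$-Lipschitz. It is a uniform limit of smooth maps whose Lipschitz constants exceed this value by arbitrarily little \cite{Ka}. A close enough approximation $h$ is joined to $\Phi_T$ by short geodesics, and it satisfies (ii).
\end{proof}

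\subsection{Growth of harmonic forms}\label{sec:growth}

Here a form is called harmonic if it is closed and coclosed. For a harmonic $k$-form $\alpha$ defined near the closure of $B(x,s)$, put $\tilde\alpha=\exp_x^*\alpha$ and
\[
\E_x(s)(\alpha)=s^{-n}\int_{\tB_x(s)}|\tilde\alpha|^2\,d\!\vol_{\tilde g}.
\]
We need a weighted Poincar\'e inequality on the Euclidean ball $\{|w|<s\}$. If $f$ is smooth up to the boundary and has mean zero, then
\begin{equation}\label{eq:poincare}
\int(s^2-|w|^2)\,|df|^2\,dw\ge2\int|f|^2\,dw .
\end{equation}
To check this, take $s=1$. The operator $f\mapsto-\operatorname{div}((1-|w|^2)\nabla f)$ is symmetric on polynomials and does not raise degrees. Let $H$ be a homogeneous harmonic polynomial of degree $m-2i$. Modulo terms of lower degree, the operator multiplies $|w|^{2i}H$ by
\[
2m+2i(2m-2i+n-2)\ge2m .
\]
Its eigenvalues on the orthogonal complement of the constants are thus at least $2$. Then \eqref{eq:poincare} follows from the density of polynomials in $C^1$.

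\begin{lemma}\label{lem:growth}
There is a universal constant $c_0\in(0,1)$ such that the following hold for all $x\in M$, all $s\le c_0/n^2$ and all harmonic $k$-forms $\alpha$ defined near the closure of $B(x,s)$.
\begin{itemize}
\item[(i)] $s\,\partial_s\E_x(s)(\alpha)\ge-\frac1{10}\E_x(s)(\alpha)$, and $\omega_n|\alpha(x)|^2\le2\,\E_x(s)(\alpha)$.
\item[(ii)] If $\alpha$ satisfies certain $\binom nk$ linear conditions, which depend on $x$ and $s$, then $s\,\partial_s\E_x(s)(\alpha)\ge\frac45\E_x(s)(\alpha)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $u=|\tilde\alpha|^2$. Unless $dw$ is written, integrals are taken with respect to $\tilde g$, over $\tB=\tB_x(s)$ or its boundary. Since $|\sec|\le1$, the components of the curvature tensor are bounded by a universal constant, and the Weitzenb\"ock term has norm at most $Cn^4$. Bochner's formula gives
\[
\Delta u\ge2|\nabla\tilde\alpha|^2-Cn^4u .
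\]
We also have $\Delta(\rho^2/2)\ge n-n\rho^2$. Green's formula for $u$ and $(s^2-\rho^2)/2$ reads
\[
\tfrac12\int(s^2-\rho^2)\Delta u=s\int_{\partial\tB}u-\int u\,\Delta(\rho^2/2).
\]
Combining these facts, we obtain
\begin{equation}\label{eq:mono}
s^{n+1}\partial_s\E_x(s)(\alpha)=s\int_{\partial\tB}u-n\int u\ \ge\ \int(s^2-\rho^2)|\nabla\tilde\alpha|^2-Cn^4s^2\int u .
\end{equation}
For $c_0$ small we have $Cn^4s^2\le\frac1{10}$, which gives the first part of (i). The inequality $\partial_s\E_x\ge-Cn^4s\,\E_x$ holds at all smaller radii too, and $\E_x(s)(\alpha)\to\omega_n|\alpha(x)|^2$ as $s\to0$. Integrating gives the second part.

For (ii), let $f:\tB\to\Lambda^k\R^n$ be the vector of components of $\tilde\alpha$ in an orthonormal frame that is parallel along rays. The linear conditions are $\int f\,dw=0$.

At a point $w$, the connection form of this frame, evaluated on a vector $v$, is up to sign the integral over $t\in[0,1]$ of the curvature endomorphism of the pair $(w,tv)$ at $tw$. Its norm is at most $C\rho|v|$ on vectors, hence at most $Ck\rho|v|$ on $k$-forms. Since $\tilde g\le g_0$, it follows that
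\[
|df|_{g_0}^2\le|df|_{\tilde g}^2\le2|\nabla\tilde\alpha|^2+Cn^3s^2|f|^2 .
\]
The volume density of $\tilde g$ lies in $[1-ns^2,1]$. Applying \eqref{eq:poincare} to the components of $f$, we get
\[
\int(s^2-\rho^2)|\nabla\tilde\alpha|^2\ge(1-ns^2)(1-Cn^3s^4)\int|f|^2\,dw\ge\tfrac9{10}\int u
\]
for $c_0$ small. Together with \eqref{eq:mono}, this proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{th:ball}}\label{sec:proofball}

Apply Lemma \ref{lem:window} with $R_0=c_0/n^2$ and $\Theta=(5\cdot12^n)^6$. This gives $R$, $h$ and $r=R/\Theta\ge e^{-Cn^2}$. By part (i) of that lemma, it suffices to bound $b_k(B(R);\R)$. Assume for a contradiction that $H^k(B(R);\R)$ has a subspace $V$ of finite dimension $m\ge2\binom nk$.

\paragraph{Harmonic representatives.}
Each class $\xi\in V$ has a smooth square-integrable representative on $B(R)$, namely the pull-back by $h$ of any smooth representative. Let $\alpha_\xi$ be the element of least norm in the $L^2$-closure of the affine space of such representatives. It is obtained by an orthogonal projection, so it depends linearly on $\xi$. It is weakly closed and weakly coclosed, hence smooth and harmonic. Integration against compactly supported closed forms is continuous in $L^2$, so $\alpha_\xi$ still represents $\xi$, by Poincar\'e duality.

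The form $h^*\alpha_\xi$ is another smooth square-integrable representative of $\xi$. Minimality and the Lipschitz bound on $h$ give
\begin{equation}\label{eq:minimal}
\int_{B(R)}|\alpha_\xi|^2\le\int_{B(R)}|h^*\alpha_\xi|^2\le(4\Theta)^{1/6}\,\vol B(R)\,\sup_{B(r)}|\alpha_\xi|^2 .
\end{equation}
For $s<R$, we regard $\E(s):\xi\mapsto\E_q(s)(\alpha_\xi)$ as a quadratic form on $V$.

\paragraph{Upper bound on the growth.}
By Lemma \ref{lem:lifts}, $N(q,y,R)\vol B(R)\le\omega_n(3R)^n$ for all $y$. Together with \eqref{eq:push} and \eqref{eq:minimal}, this yields
\[
\E(R/2)(\xi)\le6^n\,\omega_n\,(4\Theta)^{1/6}\sup_{B(r)}|\alpha_\xi|^2 .
\]
For $x\in B(r)$, the same lemma and the symmetry of $N$ give $N(x,y,r)\le N(q,y,2r)$. Lemma \ref{lem:growth}(i) and \eqref{eq:push} then imply
\[
\omega_n|\alpha_\xi(x)|^2\le2\,\E_x(r)(\alpha_\xi)\le2^{n+1}\E(2r)(\xi).
\]
In view of \eqref{eq:minimal}, this shows that $\E(s)$ is positive definite for $s\ge2r$. It also gives
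\begin{equation}\label{eq:upper}
\E(R/2)\le2\cdot12^n\,(4\Theta)^{1/6}\,\E(2r).
\end{equation}

\paragraph{Lower bound on the growth.}
Fix $s\in[2r,R/2]$. Choose an $\E(s)$-orthonormal basis of $V$ whose first $m-\binom nk$ vectors satisfy the conditions of Lemma \ref{lem:growth}(ii). Computing the trace of $s\,\partial_s\E(s)$ in this basis, we find
\[
s\,\partial_s\log\det\E(s)\ge\frac45\Big(m-\binom nk\Big)-\frac1{10}\binom nk\ge\frac m3 .
\]
Integration from $2r$ to $R/2$ gives $\det\E(R/2)\ge(\Theta/4)^{m/3}\det\E(2r)$.

Comparing with \eqref{eq:upper}, we obtain $(\Theta/4)^{1/3}\le2\cdot12^n(4\Theta)^{1/6}$, that is, $\Theta^{1/6}\le4\cdot12^n$. This contradicts the choice of $\Theta$. \qed

\section{Application to Betti numbers}\label{sec:appl}

\subsection{Real coefficients}

Combining Theorems \ref{th:struct} and \ref{th:ball} gives our main result.

\begin{theorem}\label{th:main}
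There is a universal constant $C$ such that the following holds. Let $M$ be a closed connected Riemannian $n$-manifold with $0\le\sec\le1$ and $\Ric\ge\delta$, where $0<\delta\le1$. Then, for all $k\ge2$,
\[
b_k(M;\R)\le\Big(\frac{Cn^5}\delta\Big)^{k-1}\qquad\text{and}\qquad\dim\big(\pi_k(M)\otimes\Q\big)\le\Big(\frac{Cn^5}\delta\Big)^{k-1}.
\]
\end{theorem}
\begin{proof}
The universal cover of $M$ is compact. It has the same higher homotopy groups as $M$, and its real Betti numbers are at least those of $M$. So we may assume that $M$ is simply connected, and in particular orientable.

Condition $(I_\ell)$ holds with $\ell=\pi n^{3/2}\delta^{-1/2}$. Take any point $q$, and let $r$ be given by Theorem \ref{th:ball}. Since $2\binom ni\le n^i$ for $i\ge2$, Theorem \ref{th:struct} applies with $\F=\Q$. We have $\nu\le12^n$ and $\log(1/r)\le Cn^2$, so
\[
Q\le Cn\big(n^2+\log(1/\delta)\big),\qquad K\le Cn^{3/2}\delta^{-1/2},\qquad Y\le Cn^5/\delta .
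\]
This proves the first bound. For the second, the Cartan--Serre theorem embeds $\pi_k(M)\otimes\Q=\pi_{k-1}(\Omega)\otimes\Q$ in $H_{k-1}(\Omega;\Q)$ \cite{FHT}.
\end{proof}

\begin{corollary}\label{cor:einstein}
Every closed connected Einstein $n$-manifold with $\sec\ge0$ satisfies $b_k(M;\R)\le(Cn^5)^{k-1}$ for all $k\ge2$. More generally, if $\sec\ge0$ and $\delta\le\Ric\le1$ with $\delta>0$, then $b_k(M;\R)\le(Cn^5/\delta)^{k-1}$.
\end{corollary}
\begin{proof}
When $\sec\ge0$, the bound $\Ric\le1$ implies $\sec\le1$. This gives the second statement, and the first one after rescaling if the Einstein constant is positive. If the Einstein constant is zero, then $M$ is flat and $b_k(M;\R)\le\binom nk$.
\end{proof}

Since $\binom nk\ge(n/k)^k$, the corollary shows that Einstein manifolds with $\sec\ge 0$ satisfy \eqref{eq:conj} up to a universal power, over $\R$, in all degrees $k\le\sqrt n$. Theorem \ref{th:main} also replaces the growth rate of order $n^{3/2}$ obtained in \cite{PP} by one of order $\log n$.

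\subsection{Arbitrary coefficients}

Theorem \ref{th:ball} is the only step so far that needs characteristic zero. It can be bypassed if the injectivity radius is allowed to enter the bound.

\begin{theorem}\label{th:fields}
Let $M$ be as in Theorem \ref{th:main} and simply connected. Suppose that $\inj(q)\ge r$ at some point $q$, where $0<r\le1$. Then, for every field $\F$ and all $k\ge2$,
\[
b_k(M;\F)\le\Big(Cn^{5/2}\delta^{-1/2}\log\frac n{\delta r}\Big)^{k-1}.
\]
If $n$ is even and $\sec>0$, one may take $r=1$.
\end{theorem}
\begin{proof}
The ball $B(q,r)$ is contractible and $\nu=1$. So Theorem \ref{th:struct} applies with $Q\le Cn\log(n/(\delta r))$ and $K\le Cn^{3/2}\delta^{-1/2}$. The last statement follows from Klingenberg's theorem \cite{Kl}: a closed simply connected manifold of even dimension with $0<\sec\le1$ has injectivity radius at least $\pi$.
\end{proof}

\subsection{Positively pinched manifolds}

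Under sectional pinching, which is the setting of \cite{BB}, the constant $K$ does not depend on $n$. In even dimensions this leads to the conjectured inequality itself.

\begin{theorem}\label{th:pinched}
There is a universal constant $c>0$ such that the following holds. Let $M$ be a closed connected Riemannian manifold of even dimension $n$ with $0<\delta\le\sec\le1$. Then
\[
b_k(M;\R)\le\binom nk\qquad\text{for all }k\le\frac{c\sqrt\delta}{\log(2/\delta)}\,n .
\]
\end{theorem}
\begin{proof}
As before we may assume that $M$ is simply connected, and that $k\ge1$. By Klingenberg's theorem we may take $r=1$, so that $O$ is contractible and $\nu=1$. With $\ell=\pi\delta^{-1/2}$, we have
\[
n\le Q\le Cn\log(2/\delta),\qquad K=e^3\pi\delta^{-1/2}.
\]
Take $\F=\Q$. Since $O$ is contractible, $\I=H^*(\Omega)$. The number $s_j$ of Lemma \ref{lem:gens} is then the rank of $\pi_{j+1}(M)$, which is also the number of generators of degree $j+1$ in the minimal Sullivan model of $M$ \cite{FHT}. So $b_k(M;\R)$ is at most the coefficient of $t^k$ in $\prod_{j\ge1}(1-t^{j+1})^{-s_j}$.

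For $0<t\le1/(2K)$, Lemma \ref{lem:gens} bounds the logarithm of this product by
\[
2\sum_{j\ge1}s_jt^{j+1}\le2eQ\,t\sum_{j\ge1}(Kt)^j\le4eQKt^2 .
\]
Hence $b_k(M;\R)\le t^{-k}\exp(4eQKt^2)$. For $c$ small we have $k\le Q/(4K)$, so we may choose $t^2=k/(QK)$. This gives
\[
b_k(M;\R)\le\Big(\frac{C\log(2/\delta)}{\sqrt\delta}\cdot\frac nk\Big)^{k/2}.
\]
If $c\le1/C$, the right-hand side is at most $(n/k)^k\le\binom nk$.
\end{proof}

\section{Conclusion}

For Einstein manifolds of nonnegative sectional curvature, and more generally when the Ricci curvature is pinched, each real Betti number of fixed degree is bounded by a polynomial in the dimension, however collapsed the manifold may be. The exponent $5$ in Theorem \ref{th:main} has not been optimized.

Gromov's conjecture remains open, and so does its polynomial version under the sole assumption $\sec\ge0$. The lower Ricci bound serves to make the geodesics of small index short. The upper curvature bound limits the cost of a focal point in Lemma \ref{lem:jacobi}, and it provides the local covers. Removing it would seem to require a count that ignores the geodesics created by very small regions of large curvature. A more accessible question is whether Theorem \ref{th:ball} has an analogue with finite coefficients. This would remove the injectivity radius from Theorem \ref{th:fields}.

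\end{document}
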